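\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\O{{\mathcal O}}
\def\FF{{\mathcal F}}
\def\PP{{\mathcal P}}
\def\J{{\mathcal J}}
\def\p{{\mathfrak p}}
\def\q{{\mathfrak q}}
\def\l{{\mathfrak l}}
\def\f{{\mathfrak f}}
\def\Cl{{\rm Cl}}
\def\SO{{\rm SO}}
\def\Tr{{\rm Tr}}
\def\Vol{{\rm Vol}}
\def\Aut{{\rm Aut}}
\def\End{{\rm End}}
\def\Disc{{\rm Disc}}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{nota}[theorem]{Notation}
\newtheorem{cons}[theorem]{Construction}
\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}

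\title{The distribution of 2-ranks of $(S,T)$-class groups\\ of cubic fields and of monogenized fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For almost all moduli, we determine the entire distribution of the 2-ranks of certain $(S,T)$-class groups as the field varies over cubic fields, $n$-monogenized cubic fields, or monogenized fields of any odd degree. The answer is Malle's distribution, and the effect of monogenicity is to lower its unit-rank parameter by one.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The heuristics of Cohen--Lenstra \cite{CL} and Cohen--Martinet \cite{CM}, with Malle's correction at the prime~2 \cite{Malle}, predict how often the class group of a cubic field has a given 2-rank. For integers $w,r\geq0$, let
\begin{equation}\label{eqpi}
\pi_w(r):=\frac{2^{-r(r+1)/2-wr}}{\prod_{i=1}^r(1-2^{-i})}\,\prod_{i>w}(1+2^{-i})^{-1}.
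\end{equation}
Among cubic fields of unit rank $u$, the 2-rank $r$ is expected to occur with density $\pi_u(r)$. By Euler's expansion of $\prod_{i\geq 0}(1+2^{-i}z)$, each $\pi_w$ is a probability distribution, and
\begin{equation}\label{eqmoments}
\sum_{r\geq0}2^{jr}\pi_w(r)=\prod_{i=0}^{j-1}(1+2^{i-w}).
\end{equation}
The prediction is known to give the correct mean. It is also known to fail for fields whose ring of integers has a single generator.

\begin{thm}[{\cite[Theorem 5]{Bh}, \cite[Theorem 4]{BHS}}]\label{thknown}
The mean size of the $2$-torsion subgroup of the class group of a totally real $($resp.\ complex$)$ cubic field is:
\begin{itemize}
\item[{\rm (a)}] $5/4$ $($resp.\ $3/2)$, over all cubic fields ordered by absolute discriminant;
\item[{\rm (b)}] $3/2$ $($resp.\ $2)$, over monogenized cubic fields ordered by height.
\end{itemize}
\end{thm}

Part (b), due to Bhargava, Hanke, and Shankar, was extended as an upper bound to every odd degree by Siad \cite{Siad}. Bhargava, Shankar, and Swaminathan \cite{BSS} bounded the second moments in (b) by 3 and~6. Mean values are also known for certain ray class groups \cite{Varma} and $S$-class groups \cite{Klagsbrun}. One or two moments say little about a distribution, however. Indeed, the existence of infinitely many cubic fields of 2-rank exactly one was established only recently \cite{BSSS}.

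Two questions therefore remain. What distribution lies behind Theorem~\ref{thknown}(b)? And can a complete distribution be proved in families of this kind? We answer both questions for $(S,T)$-class groups, that is, for quotients of ray class groups by the classes of finitely many primes. The sets $S$ and $T$ will lie above an integer $m$ that stays fixed while the field varies.

We should say at once what is not proved. The class group itself is the case $m=1$, whereas our distribution theorems hold for almost all $m$. They do not settle Malle's conjecture. What they do give for $m=1$ is stated in Theorem~\ref{thm1}.

\subsection{The distribution over all cubic fields}

Let $K$ be a cubic field. We call an odd prime $p$ {\bf active} for $K$ if $p\O_K=\p\q$, where $\p$ has degree~1 and $\q$ has degree~2. Given $m\geq1$, let $S$ and $T$ consist of the primes $\p$ and $\q$, respectively, above the active divisors of $m$. Set
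\begin{equation}\label{eqdef}
\Cl(K;m):=\Bigl(\mbox{ray class group of $K$ modulo }\prod_{\q\in T}\q\Bigr)\Big/\langle\,\p:\p\in S\,\rangle,
\end{equation}
and let $r(K;m)$ be its 2-rank. Thus $\Cl(K;1)=\Cl(K)$.

For an ordered family of fields, let $\nu_{m,X}(r)$ denote the proportion of its members of height (or absolute discriminant) less than $X$ that satisfy $r(K;m)=r$. We say that the 2-ranks {\bf follow the law $\pi$ for almost all $m$} if
\begin{equation}\label{eqlaw}
\lim_{Y\to\infty}\;\limsup_{X\to\infty}\;\frac1Y\sum_{m\leq Y}\;\sum_{r\geq0}\bigl|\nu_{m,X}(r)-\pi(r)\bigr|=0.
\end{equation}
Note that $X$ tends to infinity first, and that the absolute values are inside the sum over $m$. So \eqref{eqlaw} describes the distribution over fields for individual moduli, although the few exceptional moduli are allowed to depend on $X$.

\begin{thm}\label{thall}
Order cubic fields by absolute discriminant. For almost all $m$, the $2$-ranks of $\Cl(K;m)$ follow the law $\pi_2$ over totally real fields, and the law $\pi_1$ over complex fields.
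\end{thm}

\subsection{The effect of $n$-monogenicity on the distribution}

Let $K$ have odd degree $d\geq3$, and let $\alpha\in\O_K$ generate $K$. Write $f$ for the minimal polynomial of $\alpha$, and put $n=[\O_K:\Z[\alpha]]$. The pair $(K,\alpha)$, taken up to isomorphism and integer translation of $\alpha$, is {\bf monogenized} if $n=1$. For $d=3$, it is {\bf $n$-monogenized} if $\alpha$ is primitive in $\O_K/\Z$. We order such pairs by the height of \cite{BHS} when $d=3$, and by that of \cite{Siad} when $d>3$. Both are weighted maxima of the coefficients of the trace-zero translate of $f$.

We call a prime $p\nmid 2n$ {\bf active} for $(K,\alpha)$ if
\begin{equation}\label{eqactive}
f(x)\equiv(x-x_0)g(x)\!\!\pmod p,\quad\mbox{where $g$ is irreducible modulo $p$ and }\Bigl(\frac{f'(x_0)}p\Bigr)=1.
\end{equation}
Then $p\O_K=\p\q$ with $\p$ of degree 1 and $\q$ of degree $d-1$, and we define $\Cl(K;m)$ by \eqref{eqdef} using these primes. The Legendre symbol in \eqref{eqactive} is needed so that a quadratic form attached to $\alpha$ vanishes on the new local condition at $p$; see Lemma~\ref{lemq}(c).

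\begin{thm}\label{thmon}
Order monogenized cubic fields by height. For almost all $m$, the $2$-ranks of $\Cl(K;m)$ follow the law $\pi_1$ over totally real fields, and the law $\pi_0$ over complex fields.
\end{thm}

Monogenized fields thus behave as though they had one unit fewer. The same is true in higher degree.

\begin{thm}\label{thodd}
Fix an odd degree $d\geq3$ and a signature of unit rank $u$. Order the monogenized fields of this signature by height. Then the $2$-ranks of $\Cl(K;m)$ follow the law $\pi_{u-1}$ for almost all~$m$.
\end{thm}

For general $n$, both laws appear. We use the language of \cite[\S1.2]{BHS}. In particular, for a large collection $\Sigma$ of local specifications, $\rho(\Sigma)$ is the density of the pairs that are sufficiently ramified at every prime dividing $n$ to an odd power.

\begin{thm}[Main $n$-monogenic theorem]\label{thmain}
Fix $n\geq1$ and a large collection $\Sigma$ of nonempty local specifications for $n$. Order by height the $n$-monogenized cubic fields of unit rank $u$ that satisfy~$\Sigma$. Then, for almost all $m$, the $2$-ranks of $\Cl(K;m)$ follow the law
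$$\rho(\Sigma)\,\pi_{u-1}+\bigl(1-\rho(\Sigma)\bigr)\,\pi_u.$$
\end{thm}

By \eqref{eqmoments}, the mean of $2^r$ under this law is $1+2^{-u}(1+\rho(\Sigma))$, which is the value found for $m=1$ in \cite[Theorem 7]{BHS}. For $n=1$, its second moments are the numbers 3 and 6 of \cite{BSS}. The first few probabilities are as follows.
\begin{center}
\begin{tabular}{c|cccc}
 & $r=0$ & $r=1$ & $r=2$ & $r=3$\\ \hline
$\pi_2$ & .7864 & .1966 & .0164 & .0006\\
$\pi_1$ & .6291 & .3146 & .0524 & .0037\\
$\pi_0$ & .4194 & .4194 & .1398 & .0200
\end{tabular}
\end{center}

Our last theorem concerns the class groups themselves. Call a quantity $\epsilon(p,X)$ {\bf negligible} if the average of $|\epsilon(p,X)|$ over the primes $p\leq Y$ tends to 0 in the sense of \eqref{eqlaw}. Let $a_p$ denote the density of the members of the family for which $p$ is active.

\begin{thm}\label{thm1}
Take one of the families of Theorems $\ref{thall}$--$\ref{thodd}$, and let $\pi_w$ be its law.
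\begin{itemize}
\item[{\rm (a)}] Fix $r$. The proportion of members for which $\Cl(K)$ has $2$-rank $r$, the prime $p$ is active, and $\p$ is not a square in $\Cl(K)$ equals $a_p(1-2^{-r})\,\nu_{1,X}(r)$, up to a negligible error.
\item[{\rm (b)}] The $2$-ranks of the class groups $\Cl(K)$ have limiting distribution $\pi_w$ if and only if the quantity $\sum_r|\nu_{p,X}(r)-\nu_{1,X}(r)|$ is negligible.
\end{itemize}
\end{thm}

In particular, Malle's conjecture for the 2-ranks of cubic fields is equivalent to the stability of their distribution under the addition of a single auxiliary prime.

\subsection{Method of proof}

In \S\ref{secalg}, we describe the quadratic characters of $\Cl(K;m)$ as a Selmer group, and find how it changes when one prime is added to $m$. A generator $\alpha$ provides a quadratic refinement of the Hilbert pairing. When the conductor of $\Z[\alpha]$ is a square, this refinement doubles the chance that the rank goes up. Such refinements were used for abelian varieties by Poonen and Rains \cite{PR}. The idea that a structure of this kind, a spin structure, accounts for the effect of monogenicity is due to Siad and Venkatesh, whose predictions are mentioned in \cite{BSSS}.

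The resulting Markov chain is of the type found for quadratic twists of an elliptic curve by Swinnerton-Dyer \cite{SD} and Klagsbrun--Mazur--Rubin \cite{KMR}. In those works the Galois module is fixed, and the transition probabilities come from the Chebotarev density theorem. That theorem is of no use to us, as our primes stay bounded while the discriminant of $K$ grows.

Our substitute is the first moment. In \S\ref{secavg}, we bound the mean number of square classes having prescribed behavior at finitely many primes, by means of the counting theorems of \cite{Bh,BHS,Siad}. In \S\ref{secdist}, we read these bounds as a large sieve inequality on the set of pairs consisting of a field and a square class. Its dual applies to arbitrary weights, and in particular to the characteristic function of the fields of a given rank. It shows that, for each $m$, all but boundedly many primes perform one step of the Markov chain to any given accuracy. Almost every integer has many large prime factors, and the theorems follow.

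\section{Quadratic characters of $(S,T)$-class groups}\label{secalg}

This section deals with a single field $K$ of odd degree $d\geq 3$ and unit rank $u$. In \S\ref{ssdual} we recall the duality theory of its square classes, and in \S\ref{ssform} we construct the quadratic form attached to a generator. In \S\ref{ssstep} we compare $r(K;m)$ with $r(K;mp)$.

\subsection{Local and global square classes}\label{ssdual}

\begin{nota}{\em
Let $\Lambda$ be the kernel of the norm $K^\times/K^{\times2}\to\Q^\times/\Q^{\times2}$. For a place $v$ of $\Q$, define $H_v$ in the same way using $K\otimes\Q_v$ and $\Q_v$. We write these groups additively. Let $\langle\,,\rangle_v:H_v\times H_v\to\F_2$ be the sum of the Hilbert symbols at the places above $v$. Let $h_v:=2^{g_v-1}$, where $g_v$ is the number of these places. Let $U_p\subset H_p$ consist of the classes whose square roots generate unramified extensions at all primes above $p$, and set $U_\infty:=0$. Finally, let $H$ be the restricted product of the $H_v$ with respect to the $U_v$, with the pairing $\sum_v\langle\,,\rangle_v$.}
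\end{nota}

Since $d$ is odd, the group of square classes of $K\otimes\Q_v$ is the orthogonal direct sum of $H_v$ and $\Q_v^\times/\Q_v^{\times2}$. Hence $\langle\,,\rangle_v$ is nondegenerate. It is alternating, because $(c,c)=(c,-1)$ and $c$ has square norm.

An unramified class $c$ is determined by its Frobenius values $x_\l\in\F_2$ at the primes $\l\mid p$. Its norm is an unramified class with Frobenius value $\sum e_\l x_\l$, where $e_\l$ is the ramification index. Therefore
\begin{equation}\label{eqU}
U_p\cong\Bigl\{(x_\l)_{\l\mid p}:\sum e_\l x_\l=0\Bigr\},\qquad |U_p|=h_p.
\end{equation}
Each $U_v$ is isotropic. We have $|H_p|=h_p^2$ for odd $p$, while $|H_2|=2^{d-1}h_2^2$ and $|H_\infty|=2^{r_1-1}$, where $r_1$ is the number of real places. So $U_p^\perp=U_p$ for odd $p$, and
\begin{equation}\label{eqindex}
\prod_v[U_v^\perp:U_v]=2^{d+r_1-2}=2^{2u}.
\end{equation}

\begin{lemma}\label{lemdual}
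We have $\Lambda^\perp=\Lambda$ in $H$. If $L\subset H$ is a compact open isotropic subgroup, then
$$(\Lambda\cap L^\perp)^\perp=\Lambda+L\qquad\mbox{and}\qquad|\Lambda\cap L^\perp|=[L^\perp:L]^{1/2}\,|\Lambda\cap L|.$$
\end{lemma}

\begin{proof}
By class field theory and Kummer theory, $K^\times/K^{\times2}$ is a discrete subgroup of the id\`eles of $K$ modulo squares, and is its own annihilator under the Hilbert pairing. The first claim follows on splitting off the orthogonal summand that comes from $\Q$. The second follows from Pontryagin duality. The third is Poisson summation for the characteristic function of $L$, whose self-dual volume is $[L^\perp:L]^{-1/2}$.
\end{proof}

Suppose that $p$ is active. A class $c\in H_p$ is determined by its component at $\q$, and has even valuation at $\p$. Let $e_p(c)\in\F_2$ be its valuation at $\q$, and let $s_p(c)\in\F_2$ be 0 or 1 according as $c$ is or is not a square at $\p$. Then $(e_p,s_p)$ identifies $H_p$ with $\F_2^2$, and
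\begin{equation}\label{eqplane}
\langle c,c'\rangle_p=e_p(c)s_p(c')+e_p(c')s_p(c),\qquad U_p=\ker e_p.
\end{equation}
Set $W_p:=\ker s_p$. It is spanned by the class of $(1,p)\in K_\p\times K_\q$.

\begin{nota}{\em
Let $U_{m,v}:=W_v$ if $v$ is an active prime dividing $m$, and $U_{m,v}:=U_v$ otherwise. Let $U(m):=\prod_vU_{m,v}$.}
\end{nota}

\begin{lemma}\label{lemchar}
The group of quadratic characters of $\Cl(K;m)$ is isomorphic to $\Lambda\cap U(m)$.
\end{lemma}

\begin{proof}
These characters correspond to the classes $c\in K^\times/K^{\times2}$ for which $K(\sqrt c)/K$ is unramified outside $T$ and split at $S$ and at the real places. It suffices to show that such a $c$ has square norm. At an active $p\mid m$, the norm has even valuation, since $\q$ has even degree. At every other prime it is the norm of an unramified class. Hence $\Q(\sqrt{Nc})$ is unramified at all finite primes, and so equals $\Q$.
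\end{proof}

\subsection{A quadratic form attached to a generator}\label{ssform}

Let $\alpha$, $f$, and $n$ be as in the introduction, and let $\f$ be the conductor of $\Z[\alpha]$ in $\O_K$. Recall that $(f'(\alpha))$ is the product of $\f$ and the different, so that $N\f=n^2$.

\begin{cons}{\em
Let $\psi=\prod\psi_v$ be the standard character of the ad\`eles of $\Q$. For a place $\l$ of $K$ above $v$, put $\psi_\l(x):=\psi_v(\Tr(x/f'(\alpha)))$. Let $\varepsilon_\l(c)$ be the local root number, with respect to $\psi_\l$, of the quadratic character $(c,\cdot)_\l$. Then
\begin{equation}\label{eqtate}
\varepsilon_\l(cc')=\varepsilon_\l(c)\,\varepsilon_\l(c')\,(c,c')_\l
\end{equation}
by \cite[\S3]{Tate}. As $\langle\,,\rangle_v$ is alternating, we may define $Q_v:H_v\to\F_2$ by
$$(-1)^{Q_v(c)}:=\prod_{\l\mid v}\varepsilon_\l(c).$$
By \eqref{eqtate}, this is a quadratic form with polarization $\langle\,,\rangle_v$.}
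\end{cons}

\begin{lemma}\label{lemq}
\begin{itemize}
\item[{\rm (a)}] The form $Q_p$ vanishes on $U_p$ if and only if the part of $\f$ above $p$ is the square of an ideal. In particular, $Q:=\sum_vQ_v$ is defined on $H$.
\item[{\rm (b)}] The form $Q$ vanishes on $\Lambda$.
\item[{\rm (c)}] If $p$ is active for $(K,\alpha)$, then $Q_p=e_ps_p$.
\end{itemize}
\end{lemma}

\begin{proof}
The largest ideal on which $\psi_\l$ is trivial is the completion of $\f$. The formula for the root number of an unramified character therefore gives $Q_p(c)=\sum_{\l\mid p}v_\l(\f)x_\l$ for $c\in U_p$. By \eqref{eqU}, this vanishes identically exactly when the vector $(v_\l(\f))_\l$ is congruent modulo 2 to either $0$ or $(e_\l)_\l$. In the second case $v_p(N\f)\equiv d$ would be odd, which is impossible. This proves (a). Part (b) holds because a quadratic Hecke character has global root number 1.

For (c), it suffices by (a) and \eqref{eqplane} to show that $\varepsilon_\q(p)=1$. Lift the factorization \eqref{eqactive} to $\Z_p$, and put $k=(d-1)/2$. By the Hasse--Davenport relation, the root number of $(p,\cdot)_\q$ with respect to $\psi_p\circ\Tr$ is $-\bigl(\frac{-1}p\bigr)^k$. Passing to $\psi_\q$ multiplies it by the Legendre symbol of
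$$N_{K_\q/\Q_p}\bigl((\alpha-x_0)g'(\alpha)\bigr)=f'(x_0)\cdot(-1)^k\,\Disc(g).$$
Since $g$ has even degree and is irreducible modulo $p$, its discriminant is a nonresidue. Hence $\varepsilon_\q(p)=\bigl(\frac{f'(x_0)}p\bigr)=1$.
\end{proof}

The next lemma identifies the condition in (a) with the one found in \cite{BHS}.

\begin{lemma}\label{lemsuf}
Let $(K,\alpha)$ be an $n$-monogenized cubic field. Then $\f$ is a square if and only if $(K,\alpha)$ is sufficiently ramified at every prime dividing $n$ to an odd power.
\end{lemma}

\begin{proof}
Let $F=nx^3+bx^2y+\cdots$ be the associated binary cubic form, and $\theta$ a root of $F(x,1)$. Then $\O_K=\langle1,n\theta,n\theta^2+b\theta\rangle$ and $\Z[\alpha]=\Z[n\theta]$. The fractional ideal $I=\O_K+\O_K\theta$ equals $\langle1,\theta,n\theta^2\rangle$. So $nI$ is an ideal of norm $n^2$ contained in $\Z[\alpha]$, and therefore $\f=nI$.

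The primes above $p$ correspond to the irreducible factors of $F$ modulo $p$, with multiplicities as ramification indices. Let $p\mid n$. The denominator ideal $I^{-1}$ of $\theta$ has norm $n$, and its only prime factor above $p$ is the degree one prime $\l$ belonging to the root $\infty$. Thus the part of $\f$ above $p$ is $(p\l^{-1})^{v_p(n)}$. Now $p\l^{-1}$ is a square exactly when $F$ has a triple root or a finite double root modulo $p$. By \cite[Lemma 4.32]{BHS}, this is equivalent to sufficient ramification.
\end{proof}

\subsection{The effect of one additional prime}\label{ssstep}

\begin{nota}\label{notaL}{\em
For a cubic field without a chosen generator, set $n:=1$, $w:=u$, and $L_m:=U(m)$. For a pair $(K,\alpha)$, let $L_m$ be the kernel of the linear form $Q|_{U(m)}$; set $w:=u-1$ if $\f$ is a square, and $w:=u$ if it is not. In all cases, put
$$A_m:=\Lambda\cap L_m,\qquad B_m:=\Lambda\cap L_m^\perp.$$}
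\end{nota}

By Lemma \ref{lemq}, the form $Q|_{U(m)}$ involves only the primes dividing $n$, and it is zero precisely when $\f$ is a square. We have $A_m\subset B_m$, and $A_m=\Lambda\cap U(m)$ by Lemma \ref{lemq}(b). Writing $r=r(K;m)$, we find from \eqref{eqindex} and Lemmas \ref{lemdual} and \ref{lemchar} that
\begin{equation}\label{eqsizes}
|A_m|=2^r,\qquad |B_m|=\left\{\begin{array}{ll}2^{r+w}&\mbox{without a generator,}\\ 2^{r+w+1}&\mbox{with a generator.}\end{array}\right.
\end{equation}

Let $p\nmid m$ be active. Then $L_m=L'\times U_p$ and $L_{mp}=L'\times W_p$, where $L'$ is supported away from~$p$. Let $\lambda_p$ denote the restriction of $s_p$ to $B_m$.

\begin{proposition}\label{propstep}
Let $p\nmid m$ be active, and let $r=r(K;m)$.
\begin{itemize}
\item[{\rm (a)}] If $\lambda_p$ is nonzero on $A_m$, then $r(K;mp)=r-1$.
\item[{\rm (b)}] If $\lambda_p$ vanishes on $A_m$ but not on $B_m$, then $r(K;mp)=r$.
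\item[{\rm (c)}] If $\lambda_p=0$, then there is a class $c_p\in\Lambda\cap(L'\times H_p)$ with $e_p(c_p)=1$, unique modulo $A_m$. We have $r(K;mp)=r+1$ if $s_p(c_p)=0$, and $r(K;mp)=r$ otherwise. For a pair $(K,\alpha)$, the first alternative always holds.
\end{itemize}
\end{proposition}

\begin{proof}
For $c\in\Lambda\cap(L'\times H_p)$ and $c'\in B_m$, we have $0=\langle c,c'\rangle=e_p(c)\lambda_p(c')$. If $\lambda_p\neq0$, this forces $e_p(c)=0$. Hence $A_{mp}=A_m\cap\ker\lambda_p$, which gives (a) and (b).

If $\lambda_p=0$, then $H_p$ is orthogonal to $B_m$, and so lies in $\Lambda+L_m$ by Lemma \ref{lemdual}. This produces $c_p$. The group $A_{mp}$ is the kernel of $s_p$ on $A_m\oplus\F_2c_p$, which gives the stated ranks. For a pair $(K,\alpha)$, the form $Q$ vanishes on both $\Lambda$ and $L'$. Therefore $s_p(c_p)=Q_p(c_p)=0$.
\end{proof}

\section{The mean number of square classes with prescribed local behavior}\label{secavg}

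We now let the field vary. After describing our families in \S\ref{ssfam}, we prove the one averaging result that we need, Theorem \ref{thfirst}. Cubic fields ordered by discriminant are treated in \S\ref{ssdisc}, and fields with a generator in \S\ref{ssgen}.

\subsection{Families and local conditions}\label{ssfam}

\begin{defn}{\em
A {\bf basic family} $\FF$ is one of the following, with the signature fixed in each case.
\begin{itemize}
\item[(I)] All cubic fields, ordered by absolute discriminant.
\item[(II)] The $n$-monogenized cubic fields satisfying a large collection of local specifications, ordered by height. We fix the $x^2y$-coefficient $b\in[0,3n)$ of the binary cubic form, and we require $\f$ to be a square either for all members or for none.
\item[(III)] The monogenized fields of an odd degree $d\geq5$, ordered by height, with $\Tr(\alpha)\in[0,d)$ fixed.
\end{itemize}
We discard the members whose Galois group is not $S_d$; these have density zero. We write $\E_X$ and $\P_X$ for averages and proportions over the members of height, or absolute discriminant, less than~$X$.}
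\end{defn}

The integer $w$ of Notation \ref{notaL} is constant on $\FF$. The {\bf local datum} of a member at $p$ is the algebra $K\otimes\Q_p$ in Case (I), and the polynomial $f\in\Z_p[x]$ otherwise. In Cases (II) and (III), $f$ has fixed trace and ranges over a compact open set $\Sigma_p$ of separable polynomials, of measure $1-O(p^{-2})$. The size of the family is then asymptotic to the real volume of the height region times $\prod_p\Vol(\Sigma_p)$.

In every case, the local data at finitely many primes are asymptotically independent. Their limiting distributions $\mu_p$ are proportional to $1/(|\Aut|\,\Disc_p)$ in Case (I), and to Haar measure on $\Sigma_p$ otherwise. For these facts see \cite{DH}, \cite[Theorem 4.17]{BHS}, and \cite{BSW,Siad}.

The density $a_p$ of members for which $p$ is active tends to $1/2$ in Case (I). In the other cases it tends to $1/(2d-2)$, since $f'(x_0)$ is the norm of $x_0-\beta$ for a root $\beta\in\F_{p^{d-1}}$ of $g$, and half of the nonzero elements of this field have square norm.

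\begin{defn}{\em
Let $P$ be a finite set of places containing $\infty$ and the primes dividing $2n$. A {\bf local condition} $C_v$ at $v\in P$ assigns to each local datum a subset of $H_v$, possibly empty, in a locally constant and isomorphism-invariant way. Its {\bf mass} is
$${\rm mass}(C_v):=\int\frac{|C_v|}{h_v}\,d\mu_v,$$
where $\mu_\infty$ is a point mass. In Cases (II) and (III) we require $C_\infty=H_\infty$. In Case (III) we also require $C_p\subset U_p\cup W_p$ when $p$ is active, and $C_p\subset U_p^\perp$ when it is not.}
\end{defn}

\begin{theorem}\label{thfirst}
Let $N_C(K)$ be the number of nonzero $c\in\Lambda$ that lie in $C_v$ for $v\in P$ and in $U_p$ for $p\notin P$. Then:
\begin{itemize}
\item[{\rm (a)}] In Case {\rm (I)}, we have $\displaystyle\lim_{X\to\infty}\E_XN_C=\prod_{v\in P}{\rm mass}(C_v)$.
\item[{\rm (b)}] In Cases {\rm (II)} and {\rm (III)}, we have $\displaystyle\limsup_{X\to\infty}\E_XN_C\leq2\prod_{v\in P}{\rm mass}(C_v)$.
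\end{itemize}
\end{theorem}

\subsection{Cubic fields ordered by discriminant}\label{ssdisc}

{\bf Proof of Theorem \ref{thfirst}(a):} We use the following form of the theorems of \cite{DH,Bh}; see \cite[Theorem 1.3]{geosieve}. Let $k\in\{3,4\}$. Choose a set of \'etale $\Q_v$-algebras of degree $k$ for each $v$, and assume that for all large $p$ it contains every algebra whose discriminant is not divisible by $p^2$. Then the number of $S_k$-fields of absolute discriminant less than $X$ with completions in these sets is asymptotic to
\begin{equation}\label{eqmass}
\frac X2\,\sum_{R_\infty}\frac1{|\Aut(R_\infty)|}\,\prod_p\Bigl(\frac{p-1}p\sum_{R_p}\frac1{|\Aut(R_p)|\,\Disc_p(R_p)}\Bigr),
\end{equation}
where $R_v$ runs over the chosen algebras.

Let $V_4$ be the Klein subgroup of $S_4=V_4\rtimes S_3$, with Galois action given by $K$. Then $\Lambda=H^1(\Q,V_4)$, $H_v=H^1(\Q_v,V_4)$, and $h_v=|H^0(\Q_v,V_4)|$. The nonzero $c\in\Lambda$ correspond bijectively to the $S_4$-quartic fields with resolvent $K$. The discriminant of such a field is $\Disc(K)$ times the norm of the relative discriminant of $K(\sqrt c)/K$; see \cite{Heilbronn}. So the two discriminants agree at $p$ exactly when $c\in U_p$, and this holds whenever $p^2$ does not divide the quartic discriminant.

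Fix the quartic algebras at the places in $P$. The ratio of the two discriminants is then constant. Hence \eqref{eqmass} also counts our quartic fields by $|\Disc(K)|$, once $\Disc_p(R_p)$ is replaced by the discriminant of the resolvent of $R_p$. The elements of $H_v$ classify the quartic $\Q_v$-algebras whose resolvent is identified with $K\otimes\Q_v$, and each has $h_v$ automorphisms respecting that identification. Therefore the sum of $1/|\Aut(R_v)|$ over the allowed quartic algebras with this resolvent is $|C_v|/(h_v|\Aut(K\otimes\Q_v)|)$. Dividing by \eqref{eqmass} for $k=3$ gives the result. $\Box$

\subsection{Fields with a generator}\label{ssgen}

For a square class $c$, consider the form $\Phi_c(x,y):=\Tr(cxy/f'(\alpha))$. Multiplication by $\alpha$ is self-adjoint for it. Let $\Phi$ be a rational quadratic space of dimension $d$ with the same determinant as $\Phi_1$. Put $G:=\SO(\Phi)$, and let $V$ be the affine space of self-adjoint operators on $\Phi$ having the trace fixed in $\FF$.

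An operator with characteristic polynomial $f$ makes $\Phi$ into a free module of rank one over $\Q[x]/(f)$. In this way, the $G(\Q)$-orbits of such operators correspond to the $c\in\Lambda$ with $\Phi_c\cong\Phi$, and they have trivial stabilizers. Likewise, the $G(\Q_v)$-orbits correspond to the $c\in H_v$ with $\Phi_c\cong\Phi\otimes\Q_v$, and have stabilizers of order $h_v$; see \cite{BG}. Call a rational orbit {\bf generic} if $f$ has Galois group $S_d$ and $c$ is nontrivial.

Fix an invariant rational top-degree form on $G$, giving measures $dg$. We quote the following from \cite[Theorem 4.12 and Proposition 4.27]{BHS} for $d=3$, and from \cite{Siad} for unimodular lattices of odd rank. In those papers an operator is recorded as a pair of symmetric matrices, and denominators are cleared by scaling.

\begin{theorem}[\cite{BHS}, \cite{Siad}]\label{thcount}
There is a constant $\J\in\Q^\times$ with the following properties.
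\begin{itemize}
\item[{\rm (a)}] For an integrable function $\phi$ on $V(\Q_p)$,
$$\int\phi=|\J|_p\int_f\frac1{h_p}\sum_{\tau}\int_{G(\Q_p)}\phi(g\tau g^{-1})\,dg\,df,$$
where $\tau$ runs over representatives for the orbits with characteristic polynomial $f$.
\item[{\rm (b)}] Let $M\subset\Phi$ be a lattice, assumed unimodular if $d>3$. Let $\phi=\prod_p\phi_p$, where $\phi_p$ is locally constant, compactly supported, and $\SO(M_p)$-invariant, and is the characteristic function of $V(\Q_p)\cap\End(M_p)$ for almost all $p$. Let $R_X$ be the volume of the set of real polynomials of the given trace and signature and of height less than $X$. Let $k_\infty$ be the number of $G(\R)$-orbits above any one of them. Then the sum of $\phi$ over the generic $\SO(M)$-orbits on $V(\Q)$ lying above this set is
$$\Bigl(|\J|\,\Vol\bigl(\SO(M)\backslash G(\R)\bigr)\,\frac{k_\infty}{h_\infty}\,\prod_p\int\phi_p+o(1)\Bigr)R_X.$$
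\end{itemize}
\end{theorem}

\noindent{\bf Proof of Theorem \ref{thfirst}(b):} For $p\nmid n$, the self-dual $\alpha$-stable lattices in $\Phi_c$ over $\Z_p$ are the fractional ideals $\mathfrak a$ with $c\,\mathfrak a^2=(1)$. There is exactly one if $c$ has even valuations, that is, if $c\in U_p^\perp$, and there is none otherwise. So the spaces $\Phi_c$ of the classes being counted are split outside $P$. They are finite in number, and are determined by the images of $c$ in $H_v$ for $v\in P$. Fix one such space $\Phi$, and choose a lattice $M\subset\Phi$ that is self-dual outside $P$.

In Case (III) we may take $M$ unimodular. It is only necessary to check this at an active $p$, for the class $c=(1,p)$. The form $\Tr(xy/g'(\alpha))$ on the integers of $K_\q$ is unimodular and hyperbolic. Twisting it by the unit $\alpha-x_0$, whose norm $f'(x_0)$ is a square, keeps it so. Scaling a hyperbolic space by $p$ does not change it, and thus $\Phi_c\cong\Phi_1$ over $\Q_p$.

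We next choose the functions $\phi_p$. Put
$$I_p(\phi_p,\tau):=\Vol(\SO(M_p))^{-1}\int_{G(\Q_p)}\phi_p(g\tau g^{-1})\,dg.$$
Let $p\in P$. Since $\Sigma_p$ is compact and consists of separable polynomials, there is a $j$ such that every orbit above $\Sigma_p$ meets $p^{-j}\End(M_p)$. Take the characteristic function of the set of $\tau\in V(\Q_p)\cap p^{-j}\End(M_p)$ with $f\in\Sigma_p$ and $c\in C_p$, and divide it on its support by its own $I_p$. The resulting function $\phi_p$ has $I_p=1$ on the orbits with $f\in\Sigma_p$ and $c\in C_p$, and $I_p=0$ on all others.

Now fix a large $z$. For $p\notin P$, let $\phi_p$ be the characteristic function of $V(\Q_p)\cap\End(M_p)$, restricted to $f\in\Sigma_p$ if $p\leq z$. All self-dual lattices in $\Phi\otimes\Q_p$ are $G(\Q_p)$-conjugate. Hence, above $\Sigma_p$, we have $I_p=1$ if $c\in U_p$ and $I_p=0$ otherwise.

Let $M_1,M_2,\ldots$ represent the genus of $M$, and transport $\phi$ to each $M_i$ by an element of $G$ over the finite ad\`eles. Rational stabilizers are trivial. So the sum of $\phi$ over all $i$, and over all $\SO(M_i)$-orbits in a given rational orbit, is $\prod_pI_p$. This product is nonnegative, and equals 1 for every class that we wish to count. Summing Theorem \ref{thcount}(b) over $i$ therefore gives an upper bound for the number of these classes.

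We evaluate $\int\phi_p$ for $p\leq z$ by Theorem \ref{thcount}(a), divide by $R_X\prod_p\Vol(\Sigma_p)$, and let first $X$ and then $z$ tend to infinity. The constant $\J$ disappears by the product formula. The volumes of the groups combine to give
$$\sum_i\Vol\bigl(\SO(M_i)\backslash G(\R)\bigr)\prod_p\Vol(\SO(M_p))=2,$$
which is the Tamagawa number of $G$. A prime $p\notin P$ contributes $|U_p|/h_p=1$. A place $v\in P$ contributes the mass of $\{c\in C_v:\Phi_c\cong\Phi\otimes\Q_v\}$. The products of these sets over $v\in P$ are disjoint for distinct $\Phi$, and so the theorem follows on summing over $\Phi$. $\Box$

\section{The distribution of the 2-ranks}\label{secdist}

Throughout \S\S\ref{sssieve}--\ref{ssproof}, we fix a basic family $\FF$. Implied constants depend only on $\FF$; it is essential that they do not depend on $m$. In \S\ref{sssieve}, we derive two large sieve inequalities from Theorem~\ref{thfirst}. In \S\ref{sschain}, we use them to compare $\nu_{mp,X}$ with $\nu_{m,X}$. We iterate this comparison in \S\ref{ssproof}, and deduce the theorems of the introduction in \S\ref{ssded}.

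\subsection{Two large sieve inequalities}\label{sssieve}

\begin{nota}{\em
Fix $m$, and a finite set $\PP$ of primes not dividing $2nm$. Let $1_p(K)$ be 1 if $p$ is active and 0 if not. For $p\in\PP$ and $c\in B_m$, put
$$\xi_p(K,c):=\left\{\begin{array}{ll}1_p(K)-a_p&\mbox{if }c=0,\\ 1_p(K)\,(-1)^{s_p(c)}&\mbox{if }c\neq0.\end{array}\right.$$
In Case (I), put $\eta_p(K):=(-1)^{s_p(c_p)}$ if $p$ is active and $\lambda_p=0$, and $\eta_p(K):=0$ otherwise.}
\end{nota}

\begin{proposition}\label{propsieve}
Let $X$ be sufficiently large in terms of $m$ and $\PP$. Then $\E_X|B_m|\ll1$, and for all real numbers $(y_p)_{p\in\PP}$ we have:
\begin{itemize}
\item[{\rm (a)}] $\displaystyle\E_X\sum_{c\in B_m}\Bigl(\sum_{p\in\PP}y_p\,\xi_p(K,c)\Bigr)^2\ll\sum_{p\in\PP}y_p^2$;
\item[{\rm (b)}] $\displaystyle\E_X\Bigl(\sum_{p\in\PP}y_p\,\eta_p(K)\Bigr)^2\ll\sum_{p\in\PP}y_p^2\;$ in Case {\rm (I)}.
\end{itemize}
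\end{proposition}

\begin{proof}
A class in $B_m$ satisfies the local conditions $C_v=H_v$ for $v\mid n$, and $C_v=U_{m,v}^\perp$ for all other~$v$. These have mass 1 at every odd prime not dividing $n$, including those dividing $m$. The product of the masses is therefore $O(1)$, and Theorem \ref{thfirst} gives $\E_X|B_m|\ll1$.

Sort the pairs $(K,c)$ with $c\neq0$ according to the vector $(\xi_p(K,c))_p\in\{0,1,-1\}^\PP$. Its three possible entries at $p$ are local conditions of masses $1-a_p$, $a_p/2$, and $a_p/2$. Let $(Z_p)_{p\in\PP}$ be independent random variables taking the values $0,1,-1$ with these probabilities. By Theorem \ref{thfirst}, the mean number of nonzero $c\in B_m$ having a given vector is at most a constant times the probability of that vector, plus $o(1)$. There are finitely many vectors. So the terms $c\neq0$ contribute to (a) at most
$$O\Bigl(\E\Bigl(\sum y_pZ_p\Bigr)^2\Bigr)+o\Bigl(\sum y_p^2\Bigr)\ll\sum y_p^2,$$
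uniformly in $y$. By the independence of the local data, the terms $c=0$ contribute $\sum a_p(1-a_p)y_p^2+o(\sum y_p^2)$. This proves (a).

For (b), we must express the product of two signs attached to different classes in terms of a single class. Let $R$ be the set of active primes in $\PP$. Let $\Lambda_R$ be the group of $c\in\Lambda$ that lie in $U_{m,v}$ for all $v\notin R$. The map $e=(e_p)_{p\in R}:\Lambda_R\to\F_2^R$ has kernel $A_m$. By Lemma \ref{lemdual}, its image consists of the vectors $(x_p)$ with $\sum x_p\lambda_p=0$.

Consider the function $c\mapsto\sum_{p\in R}e_p(c)s_p(c)$ on $\Lambda_R$. Its polarization is $\sum_{p\in R}\langle\,,\rangle_p$, which vanishes because $\Lambda$ and the $U_{m,v}$ are isotropic. So this function is linear. It vanishes on $A_m$, and hence there are $\beta_p\in\F_2$ such that
\begin{equation}\label{eqbeta}
\sum_{p\in R}e_p(c)s_p(c)=\sum_{p\in R}\beta_pe_p(c)\qquad\mbox{for all }c\in\Lambda_R.
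\end{equation}
Taking $c=c_p$ shows that $\eta_p=(-1)^{\beta_p}$ whenever $p\in R$ and $\lambda_p=0$.

For distinct $p,p'\in R$, let $F_{p,p'}(K)$ be the sum of $(-1)^{s_p(c)+s_{p'}(c)}$ over the $c\in\Lambda_R$ for which $e(c)$ has support $\{p,p'\}$. Set $F_{p,p'}(K):=0$ if $p$ or $p'$ is inactive. By \eqref{eqbeta}, for $p,p'\in R$ this sum equals $|A_m|(-1)^{\beta_p+\beta_{p'}}$ if $\lambda_p=\lambda_{p'}$, and 0 otherwise. Letting $\lambda$ run over the linear forms on $B_m$, we obtain
$$\Bigl(\sum_py_p\eta_p\Bigr)^2\leq|A_m|\sum_\lambda\Bigl(\sum_{\substack{p\in R\\ \lambda_p=\lambda}}y_p(-1)^{\beta_p}\Bigr)^2=|A_m|\sum_{p\in R}y_p^2+\sum_{p\neq p'}y_py_{p'}F_{p,p'}(K).$$
The two local conditions $(e_p,s_p)=(1,0)$ and $(e_p,s_p)=(1,1)$ have the same mass. Theorem \ref{thfirst}(a) therefore gives $\E_XF_{p,p'}\to0$. Since $\E_X|A_m|\ll1$, part (b) follows.
\end{proof}

\subsection{The transition probabilities}\label{sschain}

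\begin{nota}{\em
Let $\kappa$ be the Markov kernel on $\Z_{\geq0}$ with
$$\kappa(r,r-1)=1-2^{-r},\qquad\kappa(r,r)=2^{-r}-2^{-r-w-1},\qquad\kappa(r,r+1)=2^{-r-w-1},$$
and let $\kappa_p:=(1-a_p)\,{\rm Id}+a_p\kappa$. Put
$$\Delta_X(m,p):=\sum_{r,r'}\Bigl|\P_X\bigl(r(K;m)=r,\ r(K;mp)=r'\bigr)-\nu_{m,X}(r)\,\kappa_p(r,r')\Bigr|.$$
We write $\|\cdot\|$ for the $\ell^1$-norm. Note that $\|\nu_{mp,X}-\nu_{m,X}\kappa_p\|\leq\Delta_X(m,p)$.}
\end{nota}

\begin{theorem}\label{thkey}
Let $\PP$ be any finite set of primes not dividing $2nm$. If $X$ is sufficiently large in terms of $m$ and $\PP$, then
$$\sum_{p\in\PP}\Delta_X(m,p)^2\ll1.$$
\end{theorem}

\begin{proof}
An operator and its adjoint have the same norm. So Proposition \ref{propsieve} implies that, for all real functions $\gamma(K,c)$ and $\gamma(K)$,
\begin{equation}\label{eqdual}
\sum_p\Bigl(\E_X\sum_{c\in B_m}\gamma\,\xi_p\Bigr)^2\ll\E_X\sum_{c\in B_m}\gamma^2,\qquad\sum_p\bigl(\E_X\,\gamma\,\eta_p\bigr)^2\ll\E_X\gamma^2,
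\end{equation}
the second inequality being for Case (I).

Let $r(K;m)=r$. Let $D_p(K)$ be the indicator of the event $r(K;mp)=r-1$, and let $N_p(K)$ be the indicator of the event that $p$ is active and $\lambda_p=0$. Proposition \ref{propstep} and the orthogonality of characters give
\begin{equation}\label{eqexpand}
\begin{array}{rcl}
D_p(K)-a_p(1-2^{-r})&=&\displaystyle\xi_p(K,0)-\frac1{|A_m|}\sum_{c\in A_m}\xi_p(K,c),\\[.2in]
\displaystyle N_p(K)-\frac{a_p}{|B_m|}&=&\displaystyle\frac1{|B_m|}\sum_{c\in B_m}\xi_p(K,c).
\end{array}
\end{equation}
The indicator of the event $r(K;mp)=r+1$ is $(N_p+\eta_p)/2$ in Case (I), and is $N_p$ in Cases (II) and~(III). By \eqref{eqsizes}, its main term is $a_p2^{-r-w-1}$ in every case.

Multiply \eqref{eqexpand} by the characteristic function of the set of $K$ with $r(K;m)=r$, and average. For each $K$, the coefficients of the $\xi_p(K,c)$ on the right are independent of $p$, and their squares have sum at most 1. Let $\delta_p(r)$ be the part of $\Delta_X(m,p)$ that comes from a given $r$. The term $r'=r$ is at most the sum of the terms $r'=r\pm1$, and all other terms vanish. Hence \eqref{eqdual} gives
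$$\sum_{p\in\PP}\delta_p(r)^2\ll\nu_{m,X}(r),$$
simultaneously for all $r$. By the Cauchy--Schwarz inequality,
$$\sum_{p\in\PP}\Delta_X(m,p)^2\leq2\sum_{r\geq0}2^r\sum_{p\in\PP}\delta_p(r)^2\ll\sum_{r\geq0}2^r\nu_{m,X}(r)=\E_X|A_m|\ll1,$$
as required.
\end{proof}

\subsection{The limiting law in a basic family}\label{ssproof}

\begin{theorem}\label{thbasic}
In a basic family, the $2$-ranks of $\Cl(K;m)$ follow the law $\pi_w$ for almost all $m$.
\end{theorem}

\begin{proof}
From \eqref{eqpi} we have $\pi_w(r)\kappa(r,r+1)=\pi_w(r+1)\kappa(r+1,r)$, so $\pi_w$ is stationary for $\kappa$. The chain is irreducible and aperiodic. Hence $\kappa^j(r,\cdot)\to\pi_w$ in $\ell^1$ for each $r$.

Let $C_0$ be the bound for $\E_X|B_m|$ in Proposition \ref{propsieve}, and let $\mathcal T$ be the set of probability distributions $\nu$ with $\sum2^r\nu(r)\leq C_0$. This set is tight, so $\nu\kappa^j\to\pi_w$ uniformly for $\nu\in\mathcal T$. The product $\kappa_{p_1}\cdots\kappa_{p_t}$ is the expectation of $\kappa^J$, where $J$ is a sum of independent Bernoulli variables with means $a_{p_i}$. These means are bounded below for large primes. Given $\epsilon>0$, we may therefore fix $t$ such that
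\begin{equation}\label{eqmix}
\|\nu\,\kappa_{p_1}\cdots\kappa_{p_t}-\pi_w\|<\epsilon
\end{equation}
for all $\nu\in\mathcal T$ and all sufficiently large primes $p_1,\ldots,p_t$.

Let $Y$ be large, and put $Z=(\log Y)^2$. Take $X$ so large that Proposition \ref{propsieve} and Theorem \ref{thkey} apply to every $k\leq Y$ in place of $m$, with $\PP$ the set of primes up to $Y$ not dividing $2nk$. Call such a prime $p$ {\bf exceptional for $k$} if $\Delta_X(k,p)>\epsilon/t$. Each $k$ has $O(t^2/\epsilon^2)$ exceptional primes. So the number of $m\leq Y$ divisible by some $kp$, with $p>Z$ exceptional for $k$, is
$$\ll\frac{t^2}{\epsilon^2}\sum_{k\leq Y}\frac Y{kZ}\ll\frac{t^2}{\epsilon^2}\cdot\frac Y{\log Y}.$$
Moreover, the number of distinct prime factors of $m$ exceeding $Z$ has normal order $\log\log Y$, by the Tur\'an--Kubilius inequality. Thus only $o(Y)$ integers $m\leq Y$ have fewer than $t$ of them.

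Let $m\leq Y$ belong to neither of these two sets. Write its radical as $m_0p_1\cdots p_t$ with all $p_i>Z$, and put $m_i=m_0p_1\cdots p_i$. Then $\|\nu_{m_i,X}-\nu_{m_{i-1},X}\kappa_{p_i}\|\leq\epsilon/t$ for each $i$. Markov kernels do not increase the $\ell^1$-norm, and $\nu_{m,X}=\nu_{m_t,X}$. Hence
$$\|\nu_{m,X}-\nu_{m_0,X}\,\kappa_{p_1}\cdots\kappa_{p_t}\|\leq\epsilon.$$
Since $\nu_{m_0,X}\in\mathcal T$, we conclude from \eqref{eqmix} that $\|\nu_{m,X}-\pi_w\|<2\epsilon$. Each of the remaining $o(Y)$ moduli contributes at most 2 to the sum in \eqref{eqlaw}. As $\epsilon$ was arbitrary, the theorem follows.
\end{proof}

\subsection{Deduction of Theorems \ref{thall}--\ref{thm1}}\label{ssded}

{\bf Proof of Theorem \ref{thall}:} This is Theorem \ref{thbasic} in Case (I), where $w=u$. $\Box$

\medskip\noindent
{\bf Proof of Theorem \ref{thmain}:} Divide the family according to the coefficient $b$, and according to the set of primes dividing $n$ at which $(K,\alpha)$ is sufficiently ramified. By Lemma \ref{lemsuf}, this gives finitely many basic families. Each has a limiting relative density, by \cite[Theorem 4.17]{BHS}. Those on which $\f$ is a square have total density $\rho(\Sigma)$ and satisfy $w=u-1$. The others satisfy $w=u$. We now apply Theorem \ref{thbasic} to each and use the triangle inequality. $\Box$

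\medskip\noindent
{\bf Proof of Theorems \ref{thmon} and \ref{thodd}:} Here $\f=(1)$, so that $w=u-1$. We divide the family according to the trace of $\alpha$ modulo $d$, and apply Theorem \ref{thbasic}. $\Box$

\medskip\noindent
{\bf Proof of Theorem \ref{thm1}:} The family is a finite union of basic families having the same $w$, and the same $a_p$ for $p\nmid d$. So Theorem \ref{thkey} and the Cauchy--Schwarz inequality show that $\Delta_X(1,p)$ is negligible. By Proposition \ref{propstep}, we have $r(K;p)=r(K;1)-1$ exactly when $p$ is active and some quadratic character of $\Cl(K)$ is nontrivial on $\p$. This proves (a).

For (b), note that $\nu_{p,X}-\nu_{1,X}$ differs from $a_p(\nu_{1,X}\kappa-\nu_{1,X})$ by at most $\Delta_X(1,p)$ in norm. Hence $\|\nu_{p,X}-\nu_{1,X}\|$ is negligible if and only if $\|\nu_{1,X}\kappa-\nu_{1,X}\|\to0$. The distributions $\nu_{1,X}$ are tight, and $\pi_w$ is the only stationary distribution of $\kappa$. So this holds if and only if $\nu_{1,X}\to\pi_w$. $\Box$

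\addcontentsline{toc}{section}{Index of notation}
\begin{center}
{\bf\large Index of notation}

\medskip
\begin{tabular}{|l|p{4in}|l|}
\hline
{\bf Notation}&{\bf Description}&{\bf In}\\ \hline\hline
$a_p$&Density of the members for which $p$ is active.&\S1.2\\ \hline
$A_m$, $B_m$, $L_m$&The Selmer group, its dual, and their local conditions.&\S\ref{ssstep}\\ \hline
$\Cl(K;m)$, $r(K;m)$&The $(S,T)$-class group and its 2-rank.&\S1.1\\ \hline
$e_p$, $s_p$&Coordinates on $H_p$ at an active prime.&\S\ref{ssdual}\\ \hline
$\f$, $Q$&The conductor of $\Z[\alpha]$ and the quadratic form of $\alpha$.&\S\ref{ssform}\\ \hline
$H_v$, $\Lambda$&Local and global square classes of square norm.&\S\ref{ssdual}\\ \hline
$\kappa$, $\kappa_p$&Markov kernels on the set of ranks.&\S\ref{sschain}\\ \hline
$\nu_{m,X}$, $\pi_w$&The observed and limiting distributions.&\S1\\ \hline
$U_v$, $W_p$&The unramified and modified local conditions.&\S\ref{ssdual}\\ \hline
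\end{tabular}
\end{center}

\begin{thebibliography}{99}

\bibitem{Bh} M.\ Bhargava, The density of discriminants of quartic rings and fields, {\it Ann.\ of Math.} {\bf 162} (2005), 1031--1063.

\bibitem{geosieve} M.\ Bhargava, The geometric sieve and the density of squarefree values of invariant polynomials, arXiv:1402.0031.

\bibitem{BG} M.\ Bhargava and B.\ H.\ Gross, Arithmetic invariant theory, in {\it Symmetry: Representation Theory and Its Applications}, Progr.\ Math.\ {\bf 257}, Birkh\"auser, 2014, 33--54.

\bibitem{BHS} M.\ Bhargava, J.\ Hanke, and A.\ Shankar, The mean number of 2-torsion elements in the class groups of $n$-monogenized cubic fields, arXiv preprint, 2020.

\bibitem{BSSS} M.\ Bhargava, A.\ Shankar, A.\ Siad, and A.\ Swaminathan, The existence of infinitely many cubic fields with class group of exact 2-rank 1, arXiv:2602.06894.

\bibitem{BSS} M.\ Bhargava, A.\ Shankar, and A.\ Swaminathan, The second moment of the size of the 2-class group of monogenized cubic fields, arXiv:2506.05539.

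\bibitem{BSW} M.\ Bhargava, A.\ Shankar, and X.\ Wang, Squarefree values of polynomial discriminants I, {\it Invent.\ Math.} {\bf 228} (2022), 1037--1073.

\bibitem{CL} H.\ Cohen and H.\ W.\ Lenstra, Jr., Heuristics on class groups of number fields, in {\it Number Theory, Noordwijkerhout 1983}, Lecture Notes in Math.\ {\bf 1068}, Springer, 1984, 33--62.

\bibitem{CM} H.\ Cohen and J.\ Martinet, \'Etude heuristique des groupes de classes des corps de nombres, {\it J.\ Reine Angew.\ Math.} {\bf 404} (1990), 39--76.

\bibitem{DH} H.\ Davenport and H.\ Heilbronn, On the density of discriminants of cubic fields II, {\it Proc.\ Roy.\ Soc.\ London Ser.\ A} {\bf 322} (1971), 405--420.

\bibitem{Heilbronn} H.\ Heilbronn, On the 2-classgroup of cubic fields, in {\it Studies in Pure Mathematics}, Academic Press, 1971, 117--119.

\bibitem{Klagsbrun} Z.\ Klagsbrun, The average sizes of two-torsion subgroups in quotients of class groups of cubic fields, arXiv preprint, 2017.

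\bibitem{KMR} Z.\ Klagsbrun, B.\ Mazur, and K.\ Rubin, A Markov model for Selmer ranks in families of twists, {\it Compos.\ Math.} {\bf 150} (2014), 1077--1106.

\bibitem{Malle} G.\ Malle, On the distribution of class groups of number fields, {\it Experiment.\ Math.} {\bf 19} (2010), 465--474.

\bibitem{PR} B.\ Poonen and E.\ Rains, Random maximal isotropic subspaces and Selmer groups, {\it J.\ Amer.\ Math.\ Soc.} {\bf 25} (2012), 245--269.

\bibitem{Siad} A.\ Siad, Monogenic fields with odd class number, Part I: odd degree, arXiv:2011.08834.

\bibitem{SD} P.\ Swinnerton-Dyer, The effect of twisting on the 2-Selmer group, {\it Math.\ Proc.\ Cambridge Philos.\ Soc.} {\bf 145} (2008), 513--526.

\bibitem{Tate} J.\ Tate, Local constants, in {\it Algebraic Number Fields: $L$-functions and Galois Properties}, Academic Press, 1977, 89--131.

\bibitem{Varma} I.\ Varma, The mean number of 3-torsion elements in ray class groups of quadratic fields, arXiv preprint, 2016.

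\end{thebibliography}

\end{document}
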